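\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\meo}{meo}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}

\title{A counting criterion for bounded generation of finite and profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a finite group is a product of \( k \) cyclic subgroups, then each of its quotients \( Q \) has an element of order at least \( |Q|^{1/k} \).
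We prove the converse: this condition forces the group to be a product of \( f(k) \) cyclic subgroups.
We also show that a profinite group is boundedly generated if and only if it has polynomial index growth and does not involve all finite groups.
As an application, every countably based pro-\( p \) group embeds in a boundedly generated profinite group.
Finally, we prove a random version of the Hrushovski--Pillay theorem with an asymptotically optimal number of factors, answering a question of Skresanov.
\end{abstract}

\section{Introduction}

The simplest way to decompose a group is to write it as a product of cyclic subgroups.
A profinite group is called \emph{boundedly generated} if it is a product of finitely many procyclic subgroups or, equivalently,
if all its finite continuous quotients are products of a fixed number of cyclic subgroups.
Among pro-\( p \) groups this property singles out the \( p \)-adic analytic ones~\cite{ddms}.
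Platonov and Rapinchuk~\cite{platonovRapinchuk} and Lubotzky~\cite{lubotzky} showed that, under standard hypotheses,
an arithmetic group over a number field has the congruence subgroup property precisely when its profinite completion is boundedly generated.

Proofs of bounded generation usually rely on detailed structural information. A basic example is the following theorem of Hrushovski and Pillay.

\begin{proposition}[{\cite[Proposition~4.3]{hrushovskiPillay}}]\label{hp}
For every \( n \) there is \( k \) such that, for all primes \( p \), each subgroup of \( \GL_n(p) \) generated by elements of order \( p \)
is a product of at most \( k \) subgroups of order~\( p \).
\end{proposition}

Liebeck and Pyber~\cite{liebeckPyber} used it to prove the Platonov--Sury conjecture that finitely generated adelic groups are boundedly generated.
Pyber~\cite{pyber} obtained the same conclusion for profinite groups of polynomial subgroup growth.

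In the opposite direction there is a trivial counting obstruction. If \( G \) is a product of \( k \) cyclic subgroups,
then every finite quotient \( Q \) of \( G \) has an element of order at least \( |Q|^{1/k} \).
In particular, \( G \) has \emph{polynomial index growth}: \( |Q : Q^m| \leq m^k \) for all such \( Q \) and all \( m \),
where \( Q^m \) is the subgroup generated by \( m \)-th powers.
Polynomial index growth is equivalent to bounded generation for pro-\( p \) groups and for the profinite completions of arithmetic groups mentioned above.
Balog, Pyber and Mann~\cite{bpm} showed that in general it is weaker. We refer to~\cite[Chapter~12]{lubotzkySegal} and~\cite{pyberSegal} for more on these two properties.
This leads to the following problem.
\smallskip

\noindent
\textbf{Question.}
\emph{Which profinite groups are boundedly generated? Is there any obstruction other than counting?}
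\smallskip

Our main result says that there is no other obstruction.

\begin{theorem}\label{main}
For every \( \epsilon > 0 \) there is an integer \( k \) with the following property.
If every quotient \( Q \) of a finite group \( G \) has an element of order at least \( |Q|^\epsilon \), then \( G \) is a product of \( k \) cyclic subgroups.
\end{theorem}

We derive it from a version whose hypothesis is often easier to check. A \emph{section} of a group is a quotient of a subgroup.

\begin{theorem}\label{pig}
For every \( b \geq 4 \) there is an integer \( k \) with the following property.
Let \( G \) be a finite group with no section \( \Alt(n) \), \( n > b \), and suppose that \( |G : G^m| \leq m^b \) for all \( m \geq 1 \).
Then \( G \) is a product of \( k \) cyclic subgroups.
\end{theorem}

The restriction on sections cannot be dropped. The simple groups \( \SL_n(2) \) have exponent at least \( 2^{cn^2} \) for an absolute \( c > 0 \),
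but their element orders are below \( 2^n \).

\begin{corollary}\label{prof}
The following are equivalent for a profinite group \( G \).
\begin{enumerate}
\item \( G \) is boundedly generated.
\item For some \( \epsilon > 0 \), every finite continuous quotient \( Q \) of \( G \) has an element of order at least \( |Q|^\epsilon \).
\item \( G \) has polynomial index growth, and some finite group is not a section of any finite continuous quotient of~\( G \).
\end{enumerate}
In particular, a prosoluble group is boundedly generated if and only if it has polynomial index growth.
\end{corollary}

We know of no earlier characterization of this kind, even for prosoluble groups. Note that finite generation is not assumed.

The factors in our proof are chosen at random. A second moment computation reduces the problem to a power-saving estimate
in each faithful irreducible representation of each quotient \( Q \) (Lemma~\ref{criterion}).
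If \( Q \) has large exponent modulo its Fitting subgroup, then the saving comes from an arbitrary transversal of a nilpotent normal subgroup (Proposition~\ref{transversal}).
Otherwise it comes from a random cyclic subgroup (Proposition~\ref{cyclic}).
The classification of finite simple groups is needed only when \( G \) is not soluble.

The analytic and adelic examples might suggest that boundedly generated groups are built from finitely many abelian, semisimple and finite rank pieces.
The criterion shows that this is far from true.

\begin{theorem}\label{embed}
There is an absolute constant \( k \) such that, for every prime \( p \), every finite \( p \)-group embeds in a finite soluble group which is a product of \( k \) cyclic subgroups.
Moreover, there is a prosoluble group which is a product of \( k \) procyclic subgroups and contains every countably based pro-\( p \) group as a closed subgroup.
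\end{theorem}

For instance, a boundedly generated profinite group can contain a nonabelian free pro-\( p \) group.

The second moment method also sharpens Proposition~\ref{hp}.
Skresanov~\cite{skresanov} proved that in large characteristic \( p \), a finite linear group generated by elements of order \( p \)
is a product of \( 11 \) random Sylow \( p \)-subgroups with high probability. He asked whether Proposition~\ref{hp} holds for random subgroups of order~\( p \).
It does, over any field, and with almost as few factors as counting permits.

\begin{theorem}\label{randhp}
Let \( n \geq 1 \) and \( \epsilon > 0 \), and let \( \F \) be a field whose characteristic \( p \) is sufficiently large in terms of \( n \) and \( \epsilon \).
Let \( G \neq 1 \) be a finite subgroup of \( \GL_n(\F) \) generated by elements of order \( p \), and put \( d = \log_p |G| \).
If \( k \geq d + 9\log_2 d + 13 \), then the product of \( k \) independent uniformly random subgroups of order \( p \) equals \( G \) with probability at least \( 1 - \epsilon \).
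\end{theorem}

At least \( d \) factors are always necessary, and \( d < n^2 \) when \( \F = \F_p \).

It is instructive to compare Theorem~\ref{main} with the Liebeck--Nikolov--Shalev conjecture, now a theorem of Gill, Lifshitz, Pyber and Szab\'o~\cite{glps, lifshitz}.
It states that a nonabelian finite simple group \( G \) is a product of \( O(\log|G|/\log|A|) \) conjugates of any subset \( A \) with \( |A| \geq 2 \).
There counting is the only obstruction for simple groups and arbitrary factors, while here it is the only obstruction for arbitrary groups and cyclic factors.
We do not know whether one can take \( k = O(1/\epsilon) \) in Theorem~\ref{main}.

Section~\ref{struct} collects the structural consequences of polynomial index growth. Section~\ref{rand} sets up the second moment argument and treats semisimple groups.
The two key estimates occupy Sections~\ref{transsec} and~\ref{cycsec}. The theorems are proved in Sections~\ref{mainsec}--\ref{hpsec}.

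\section{Groups of polynomial index growth}\label{struct}

From now on groups are finite unless stated otherwise. We write \( \exp G \) for the exponent of \( G \), \( \meo G \) for the maximal order of an element,
and \( F(G) \), \( F^*(G) \), \( \Phi(G) \) for the Fitting, generalized Fitting and Frattini subgroups.
A group is \emph{semisimple} if it is a direct product of nonabelian simple groups. All terms of a normal series are normal in the whole group.

Fix \( b \geq 4 \). Let \( \Gamma_b \) be the class of groups with no section \( \Alt(n) \), \( n > b \), and let \( \PP_b \) be the class of groups satisfying the hypotheses of Theorem~\ref{pig}.
Thus \( G \in \Gamma_b \) lies in \( \PP_b \) if and only if \( |Q| \leq (\exp Q)^b \) for every quotient \( Q \) of \( G \). In particular, \( \PP_b \) is closed under quotients.
Until the end of the proof of Theorem~\ref{pig}, the letters \( C \) and \( c \) denote positive constants which depend only on \( b \) and may change from one occurrence to the next,
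and ``bounded'' means bounded in terms of~\( b \).

For every nonabelian simple group \( T \), the group \( \Out T \) is soluble of derived length at most \( 3 \) and has order \( O(\log |T|) \), and \( |\Aut T| \leq |T|^2 \); see~\cite[Chapter~5]{kleidman}.
If \( T \in \Gamma_b \), then \( T \) has bounded order or is of Lie type and bounded rank. Hence it has the following properties.
\begin{enumerate}
\item[(S1)] If a quasisimple cover of \( T \) has a nontrivial irreducible complex representation of degree \( e \), then \( |T| \leq e^C \) (Landazuri and Seitz~\cite{landazuriSeitz}).
\item[(S2)] \( |\chi(x)| \leq \chi(1)|T|^{-c} \) for all \( x \neq 1 \) and all nontrivial irreducible characters \( \chi \) of \( T \) (Gluck~\cite{gluck}).
\item[(S3)] \( \exp T \) is the least common multiple of the orders of boundedly many elements.
\end{enumerate}
For (S3), note that an element of prime power order is unipotent or lies in a maximal torus. Maximal tori are abelian and form boundedly many conjugacy classes.

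The theorem of Babai, Cameron and P\'alfy~\cite{bcp} states that a primitive permutation group of degree \( n \) in \( \Gamma_b \) has order at most \( n^C \).
Applied to affine groups, it shows that an irreducible subgroup of \( \GL_e(q) \) in \( \Gamma_b \) has order at most \( q^{Ce} \).

\begin{lemma}\label{trans}
A transitive permutation group of degree \( n \) in \( \Gamma_b \) has exponent at most \( n^C \).
\end{lemma}
\begin{proof}
The group embeds in an iterated wreath product of primitive groups which are sections of it and whose degrees have product \( n \).
Its exponent divides the product of their orders.
\end{proof}

The next lemma is standard. Primitive linear groups are understood to be irreducible, so their normal subgroups act homogeneously.

\begin{lemma}\label{prim}
Let \( L \) be a primitive linear group over \( \CC \) or \( \F_p \). Let \( Z \) be a maximal abelian normal subgroup of \( L \), and put \( L_0 = C_L(Z) \), \( F^* = F^*(L_0) \) and \( U = F^*/Z \).
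\begin{enumerate}
\item \( Z \) is cyclic and \( U = W \times T_1 \times \dots \times T_t \), where \( W \) is abelian and the \( T_i \) are nonabelian simple.
The group \( U \) is a direct product of minimal normal subgroups of \( L/Z \), and \( C_{L_0}(U)/Z \) is abelian of order at most \( |W| \).
\item A faithful absolutely irreducible representation of \( F^* \) over \( \CC \) or a finite field has degree \( |W|^{1/2} e_1 \cdots e_t \).
Here \( e_i \geq 2 \) is the degree of an irreducible representation, over the same field, of a quasisimple cover of~\( T_i \).
\end{enumerate}
\end{lemma}
\begin{proof}
The group \( Z \) is cyclic by homogeneity. Put \( F = F(L_0) \). Maximality of \( Z \) gives \( Z = Z(F) = Z(F^*) = C_{L_0}(F^*) \).
If \( W = F/Z \) were nonabelian, then \( F'Z \cap Z_2(F) \) would be an abelian normal subgroup larger than \( Z \).
So commutation defines an alternating form \( W \times W \to Z \). By maximality of \( Z \), it is nondegenerate on every \( L \)-invariant subgroup of \( W \),
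so such subgroups have invariant complements. Also \( C_{L_0}(U)/Z \) embeds in \( \Hom(U, Z) \). This proves~(1).

The group \( F^* \) is a central product of \( F \) and the components of \( L_0 \), so a representation as in~(2) is a tensor product of faithful absolutely irreducible
representations of these groups. The factor corresponding to \( F \) has degree \( |W|^{1/2} \), because \( F \) has class at most~\( 2 \).
\end{proof}

Arguments of the following type are familiar in the study of polynomial index growth, compare~\cite{bpm, pyberSegal}.

\begin{proposition}\label{series}
Let \( G \in \PP_b \).
\begin{enumerate}
\item Each nonabelian chief factor of \( G \) has boundedly many simple factors.
\item \( G/\Phi(G) \) has a normal series of bounded length in which every factor is abelian or semisimple.
\end{enumerate}
\end{proposition}
\begin{proof}
Let \( M = T^n \) be a nonabelian chief factor. Then \( M \leq G/C_G(M) \leq \Aut T \wr S \), where \( S \in \Gamma_b \) is transitive of degree \( n \).
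Lemma~\ref{trans} gives \( |T|^n \leq (|T|^2 n^C)^b \), which proves~(1).

For a group \( H \), let \( D(H) \) be the least normal subgroup for which \( H/D(H) \) is the direct product of an abelian and a semisimple group.
Let \( \ell(H) \) be the least \( i \) with \( D^i(H) = 1 \). Then \( \ell \) is subadditive in extensions and does not increase on passing to quotients or normal subgroups.
On a subdirect product it equals the maximum over the factors.
The group \( G/\Phi(G) \) is a subdirect product of primitive permutation groups, so it suffices to bound \( \ell(Q) \) for primitive \( Q \in \PP_b \).

If the socle of \( Q \) is nonabelian, then \( Q \) is a subdirect product of the groups \( Q/C_Q(M) \), where \( M \) is a minimal normal subgroup.
These have bounded \( \ell \) by~(1) and the structure of \( \Out T \).

Otherwise \( Q = M \rtimes H \), where \( H \) acts faithfully and irreducibly on the \( \F_p \)-space \( M \).
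Write \( M = M_1 \oplus \dots \oplus M_n \), where \( H \) induces a transitive group \( S \) on the summands and the stabilizer of \( M_1 \) induces a primitive group \( L \) on \( M_1 \).
Then \( H \leq L \wr S \), so
\[ |M_1|^n \leq (\exp Q)^b \leq (p\,|L|\,n^C)^b. \]
Since \( |L| \leq |M_1|^C \), the number \( n \) is bounded, and then \( |M_1| \leq (p|L|)^C \).
The group \( H \cap L^n \) has bounded index in \( H \) and is a subdirect product of normal subgroups of \( L \). It remains to bound \( \ell(L) \).

Use the notation of Lemma~\ref{prim} and put \( w = |W|^{1/2} \). An irreducible \( F^* \)-submodule of \( M_1 \) is faithful; let \( \F_q \) be its endomorphism field.
Then \( |Z| < q \), hence \( |L : L_0| < q \). Also \( |T_i| \leq q^{Ce_i} \). Since
\[ |L| \leq q^2 \cdot |W| \cdot |\Aut W| \cdot t! \cdot \prod_i |T_i|^2, \]
we obtain
\[ w e_1 \cdots e_t \leq \log_q |M_1| \leq C\,(1 + \log^2 w + t^2 + e_1 + \dots + e_t). \]
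Now \( e_1 \cdots e_t \geq 2^t \) and \( e_1 + \dots + e_t \leq t2^{1-t} e_1 \cdots e_t \). Hence \( w 2^t \leq C(1 + \log^2 w + t^2) \), so \( w \) and \( t \) are bounded.
The elements of \( L_0 \) which centralize \( W \) and normalize each \( T_i \) therefore form a normal subgroup of bounded index in \( L_0 \).
It induces on \( U \) a group between \( \prod T_i \) and \( \prod \Aut T_i \). As \( L/L_0 \), \( C_{L_0}(U)/Z \) and \( Z \) are abelian, \( \ell(L) \) is bounded.
\end{proof}

\begin{corollary}\label{expmeo}
If \( K \) is a quotient of a normal subgroup of a group in \( \PP_b \), then \( \exp K \leq (\meo K)^C \).
\end{corollary}
\begin{proof}
The group \( K \) has a normal series of bounded length with nilpotent or semisimple factors.
A nilpotent factor has exponent at most \( \meo K \), and a semisimple one has exponent at most \( (\meo K)^C \) by~(S3).
\end{proof}

\section{Random products}\label{rand}

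Let \( \pi \) be an irreducible unitary representation of \( G \) with character \( \chi \). For a function \( \mu \) on \( G \) put \( \pi(\mu) = \sum_g \mu(g)\pi(g) \).
A \emph{random measure} is a random variable whose values are probability measures on \( G \); it is allowed to be constant. For a random measure \( \mu \) define
\[ r_\mu(\chi) = \frac{\E \tr \pi(\mu)^*\pi(\mu)}{\chi(1)} \in [0, 1]. \]
If \( \mu \) is the uniform measure on a random subgroup, then \( r_\mu(\chi) \) is the expected dimension of the fixed space of that subgroup, divided by \( \chi(1) \).
The next identity is a form of the generalized Frobenius formula of~\cite{glps}.

\begin{lemma}\label{moment}
Let \( \mu_1, \dots, \mu_k \) be independent random measures on \( G \) whose distributions are invariant under conjugation, and let \( \mu = \mu_1 * \dots * \mu_k \). Then
\[ \E\, |G| \sum_{g \in G} \mu(g)^2 = \sum_\chi \chi(1)^2\, r_{\mu_1}(\chi) \cdots r_{\mu_k}(\chi). \]
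\end{lemma}
\begin{proof}
By the Plancherel formula, \( |G| \sum_g \mu(g)^2 = \sum_\chi \chi(1) \tr \pi(\mu)^*\pi(\mu) \).
By Schur's lemma, \( \E\, \pi(\mu_j)^*\pi(\mu_j) \) is the scalar \( r_{\mu_j}(\chi) \). Take expectations over \( \mu_1, \dots, \mu_k \) in turn.
\end{proof}

\begin{lemma}\label{criterion}
Let \( G \in \PP_b \), and let \( \mu_1, \dots, \mu_u \) be random measures on \( G \), each of whose values is supported in a product of \( k \) cyclic subgroups.
Let \( K, \delta > 0 \), and suppose that for every irreducible character \( \chi \) there is \( j \) with
\[ r_{\mu_j}(\chi) \leq K\, |G : \ker\chi|^{-\delta}. \]
Then \( G \) is a product of \( k' \) cyclic subgroups, where \( k' \) depends only on \( b, u, k, K, \delta \).
\end{lemma}
\begin{proof}
Conjugating \( \mu_j \) by an independent uniform element of \( G \) does not change \( r_{\mu_j} \), so we may assume that its distribution is invariant.
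Let \( \mu \) be the convolution of \( l = \lceil (b+2)/\delta \rceil \) copies of each \( \mu_j \), all independent.
A character with \( |G : \ker\chi| = m \) factors through \( G/G^m \), so the sum of \( \chi(1)^2 \) over such characters is at most \( m^b \). By Lemma~\ref{moment},
\[ \E\, |G| \sum_g \mu(g)^2 \leq \sum_{m \geq 1} m^b K^l m^{-b-2} \leq 2K^l. \]
By the Cauchy--Schwarz inequality, some product \( X \) of \( ukl \) cyclic subgroups has \( |X| \geq |G|/(2K^l) \).
Take a maximal family of disjoint translates \( g_1X, \dots, g_nX \). Then \( n \leq 2K^l \) and
\( G = \bigcup_i g_iXX^{-1} = \langle g_1 \rangle \cdots \langle g_n \rangle XX^{-1} \).
\end{proof}

Write \( |x| \) for the order of \( x \) and \( \tau(m) \) for the number of divisors of \( m \). If \( |x| = m \) and \( 0 < \delta \leq 1 \), then
\begin{equation}\label{divisor}
\frac{1}{m}\sum_{j=1}^m |x^j|^{-\delta} = \frac{1}{m}\sum_{d \mid m} \varphi(d) d^{-\delta} \leq \tau(m)\, m^{-\delta}.
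\end{equation}
Recall that \( \tau(m) \leq 2\sqrt{m} \) and \( \tau(m) = m^{o(1)} \).

\begin{proposition}\label{semisimple}
A semisimple normal subgroup \( N \) of a group \( G \in \PP_b \) is a product of boundedly many cyclic subgroups.
\end{proposition}
\begin{proof}
Write \( N = \prod_i T_i \). The quotients of \( N \) are its direct factors \( N_I = \prod_{i \in I} T_i \).
Let \( Q \) be the group induced by \( G \) on the normal closure of \( N_I \). By Proposition~\ref{series}(1), for some bounded \( n \) the number \( \exp Q \) divides
\[ n! \cdot \exp N_I \cdot \operatorname{lcm}_{i \in I} |\Out T_i|. \]
We have \( |\Out T| \leq |T|^{1/2b} \) for all but boundedly many simple groups \( T \), so the last factor is at most \( C|N_I|^{1/2b} \).
Thus \( |N_I| \leq |Q| \leq (C \exp N_I)^b |N_I|^{1/2} \), and therefore \( |N_I| \leq (\exp N_I)^C \). So \( N \in \PP_{b'} \) for a bounded~\( b' \).

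By (S3) we can choose boundedly many elements \( g_1, \dots, g_u \in N \) such that, for every \( i \), the orders of their projections to \( T_i \) have least common multiple \( \exp T_i \).
Let \( \mu_j \) be uniform on \( \langle g_j \rangle \), and let \( \chi \) be a faithful irreducible character of \( N_I \).
Some \( g_j \) has order \( m \geq (\exp N_I)^{1/u} \geq |N_I|^c \) in \( N_I \). By (S2), every \( x = (x_i) \in N_I \) satisfies
\[ |\chi(x)|/\chi(1) \leq \prod_{x_i \neq 1} |T_i|^{-c} \leq |x|^{-c}. \]
Averaging over the powers of \( g_j \) and using~\eqref{divisor}, we get \( r_{\mu_j}(\chi) \leq C|N_I|^{-c} \). Now apply Lemma~\ref{criterion} to~\( N \).
\end{proof}

\section{Transversals of nilpotent normal subgroups}\label{transsec}

This section is devoted to the following estimate. Nothing is assumed about how \( \mu \) is distributed inside the cosets of~\( N \).

\begin{proposition}\label{transversal}
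Let \( N \) be a nilpotent normal subgroup of \( Q \in \PP_b \), and let \( \mu \) be a probability measure on \( Q \) whose image on \( Q/N \) is uniform.
Then every faithful irreducible character \( \chi \) of \( Q \) satisfies
\[ r_\mu(\chi) \leq 2\, \bigl(\exp (Q/F(Q))\bigr)^{-c}. \]
\end{proposition}

We need two lemmas on complex linear groups.

\begin{lemma}\label{jordan}
If \( \Delta \leq \GL_e(\CC) \) is irreducible and lies in \( \Gamma_b \), then \( \Delta^m \) is abelian for some \( m \leq e^C \).
\end{lemma}
\begin{proof}
We have \( \Delta \leq L \wr S \), where \( S \) is transitive of degree \( n \), \( L \) is a primitive linear group of degree \( e/n \), and both are sections of \( \Delta \).
Apply Lemma~\ref{prim} to \( L \). Here \( Z \) consists of scalars and \( L_0 = L \). By (S1), \( |U| \leq (e/n)^C \).

Write \( U = \prod U_i \) with \( U_i \) minimal normal in \( L/Z \). Each \( U_i \) is generated by one \( L \)-orbit, on which \( L/C_L(U_i) \) acts faithfully.
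So \( \exp (L/C_L(U_i)) \leq |U_i|^C \) by Lemma~\ref{trans}, and hence \( \exp (L/Z) \leq |W| \cdot |U|^C \leq (e/n)^C \).
Put \( m = \exp S \cdot \exp (L/Z) \). Then \( m \leq e^C \) and \( \Delta^m \leq Z \times \dots \times Z \).
\end{proof}

If \( x \) acts on an abelian group \( W \), then \( [W, x] \) denotes the image of \( x - 1 \), so that \( |[W, x]| = |W : C_W(x)| \).

\begin{lemma}\label{trace}
Let \( V \) be a complex vector space, and let \( H \leq \GL(V) \) be a finite group with an irreducible normal \( p \)-subgroup \( P \).
Then there is a finite \( \F_p[H/P] \)-module \( W \) such that
\begin{enumerate}
\item \( |\tr x| \leq |[W, x]|^{-1/2} \dim V \) for all \( x \in H \);
\item every \( p' \)-element of \( C_H(W) \) is scalar.
\end{enumerate}
\end{lemma}
\begin{proof}
The module \( V \) is induced from a primitive module \( V_0 \) of a subgroup \( J \). Since \( P \) is irreducible, \( H = PJ \) and \( P_0 = P \cap J \) is irreducible on \( V_0 \).
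We identify \( H/P \) with \( J/P_0 \).

Let \( E \) be the image of \( P_0 \) in \( \GL(V_0) \). Its center consists of scalars, and \( W_0 = E/Z(E) \) is elementary abelian by Lemma~\ref{prim}(1). Thus \( W_0 \) is a \( J/P_0 \)-module.
Coset representatives of \( Z(E) \) in \( E \) span \( \End V_0 \). They are eigenvectors for the conjugation action of \( E \) with distinct characters, so they form a basis.
Conjugation by \( j \in J \) is monomial in this basis, and its trace is \( |\tr (j|_{V_0})|^2 \). Hence
\begin{equation}\label{weil}
|\tr (j|_{V_0})|^2 \leq |C_{W_0}(j)| = (\dim V_0)^2 / |[W_0, j]|.
\end{equation}

Take an \( H \)-invariant central series \( 1 = Z_0 \leq \dots \leq Z_l = P \) with elementary abelian factors. Put \( P_a = P_0Z_a \) and \( J_a = JZ_a \).
For \( 1 \leq a \leq l \) the subgroup \( P_{a-1} \) is normal in \( P_a \), and \( W_a = P_a/P_{a-1} \) is an \( \F_p[J/P_0] \)-module.
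The coset space \( J_a/J_{a-1} \) is identified with \( W_a \), and \( x \in J_a \) acts on it as an affine map whose linear part is given by \( xP \).
Put \( W = W_0 \oplus W_1 \oplus \dots \oplus W_l \).

Let \( x \in H \) fix a point \( uJ_a \) of \( H/J_a \), where \( u \in P \). On the fiber of \( H/J_{a-1} \to H/J_a \) over this point, \( x \) acts as \( x^u \) acts on \( J_a/J_{a-1} \).
So it fixes at most \( |C_{W_a}(x)| \) points of the fiber. It follows that \( x \) fixes a proportion at most \( \prod_{a=1}^l |[W_a, x]|^{-1} \) of the points of \( H/J \).
A fixed point \( uJ \) contributes \( \tr (x^u|_{V_0}) \) to \( \tr x \), and \( x^uP = xP \). Together with~\eqref{weil} this proves~(1).

Now let \( x \in C_H(W) \) be a \( p' \)-element. If \( x \) acts trivially on \( H/J_a \), then it acts on each fiber above as a translation of order prime to \( p \), so it acts trivially on \( H/J_{a-1} \).
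Hence all \( P \)-conjugates of \( x \) lie in \( J \). They centralize \( E/Z(E) \) and \( Z(E) \), so by coprime action they centralize \( E \) and are scalar on \( V_0 \).
Thus all these conjugates act by scalars on each summand \( uV_0 \) of \( V \), and so they commute.
For \( u \in P \), the element \( x^{-1}x^u \in P \) is therefore a \( p' \)-element, hence trivial. So \( x \) centralizes \( P \), and (2) follows from Schur's lemma.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{transversal}.}
We may assume that \( r_\mu(\chi) = 1/D \) for some \( D \geq 1 \). It suffices to find \( m \leq (2D)^C \) such that \( Q^m \) is nilpotent.

Let \( \theta \) be an irreducible constituent of \( \chi|_N \), and let \( I \) be its inertia group. Then \( \chi \) is induced from an irreducible character \( \psi \) of \( I \) lying over \( \theta \).
As \( N \) is nilpotent, \( \theta \) is afforded by \( \bigotimes_p V_p \), where \( V_p \) is an irreducible module for the Sylow \( p \)-subgroup \( N_p \).
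By Clifford theory, \( \psi \) is afforded by a tensor product
\[ \rho \otimes \bigotimes_p \sigma_p \]
of projective unitary representations of \( I \). Here \( \rho \) is an irreducible projective representation of \( I/N \), say of degree \( e \).
The representation \( \sigma_p \) acts on \( V_p \), and on \( N \) it agrees up to scalars with the given action of \( N_p \).

Let \( H_p \) be the group of all scalar multiples of the matrices \( \sigma_p(x) \), \( x \in I \), that have determinant \( 1 \).
Since \( \dim V_p \) is a power of \( p \), those with \( x \in N \) form an irreducible normal \( p \)-subgroup of \( H_p \).
Lemma~\ref{trace} provides a module for \( H_p \), which we regard as an \( \F_p[I/N] \)-module \( W_p \). Put \( W = \bigoplus_p W_p \).

Let \( \nu \) be the distribution of \( (x^{-1}y)^g \), where \( x, y \) have distribution \( \mu \), \( g \) is uniform in \( Q \), and all three are independent.
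Then \( \nu \) is invariant under conjugation and uniform modulo \( N \). By the formula for induced characters and Lemma~\ref{trace}(1),
\[ \frac{1}{D} = \sum_{x \in Q} \nu(x)\frac{\chi(x)}{\chi(1)} = \sum_{x \in I} \nu(x)\frac{\psi(x)}{\psi(1)}
\leq \frac{1}{|Q : I|\, e}\; \E_{x \in I/N} \frac{|\tr \rho(x)|}{|[W, x]|^{1/2}}. \]
The mean of \( |\tr\rho(x)|^2 \) is \( 1 \), because \( \rho \) is irreducible. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{three}
|Q : I| \leq D, \qquad e \leq D, \qquad \E_{x \in I}\, |[W, x]|^{-1} \geq D^{-2}.
\end{equation}

We use these three inequalities in turn. Let \( I_0 \) be the core of \( I \) in \( Q \). By Lemma~\ref{trans}, \( m_1 = \exp (Q/I_0) \leq D^C \).

Next, lift the image of \( \rho \) to a finite subgroup of \( \SL_e(\CC) \). By Lemma~\ref{jordan}, there is \( m_2 \leq D^C \) such that \( \rho(I^{m_2}) \) is abelian modulo scalars.

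The last mean in~\eqref{three} is the number of orbits of \( I \) on \( W \) divided by \( |W| \). So it can only grow when \( I \) is replaced by a cyclic subgroup.
Any automorphism \( y \) of \( W \) has an orbit of length \( |y| \): in each \( W_p \) take a vector whose annihilator is generated by the minimal polynomial of \( y \), and add these vectors.
This orbit lies in a coset of \( [W, y] \), so \( |[W, y]| \geq |y| \). If an element of \( I \) acts on \( W \) with order \( n \), then~\eqref{divisor} now yields
\( D^{-2} \leq \tau(n)/n \leq 2n^{-1/2} \), that is, \( n \leq 4D^4 \). By Corollary~\ref{expmeo},
\[ m_3 = \exp (I_0/C_{I_0}(W)) \leq (2D)^C. \]

Put \( m = m_1m_2m_3 \). Then \( Q^m \leq I^{m_2} \cap C_I(W) \). Modulo scalars, \( \rho(Q^m) \) is abelian and each \( \sigma_p(Q^m) \) is a \( p \)-group, by Lemma~\ref{trace}(2).
Hence \( Q^m/(Q^m \cap \ker\psi) \) is nilpotent. As \( Q^m \) is normal in \( Q \) and the conjugates of \( \ker\psi \) intersect in \( \ker\chi = 1 \), the group \( Q^m \) is nilpotent. \qed

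\section{Random cyclic subgroups}\label{cycsec}

Proposition~\ref{transversal} says little when most of the exponent of \( Q \) comes from \( F(Q) \). In this case we find a large abelian normal subgroup of bounded rank.

\begin{lemma}\label{abelian}
If \( \exp F(Q) \geq |Q|^{1/2b} \), then \( Q \) has an abelian normal subgroup \( A \) of rank at most \( R \) with \( \exp A \geq |Q|^c \), where \( R \) is an integer depending only on~\( b \).
\end{lemma}
\begin{proof}
Let \( P \neq 1 \) be a Sylow subgroup of \( F(Q) \), of order \( p^n \) and exponent \( p^k \). Call \( p \) good if \( n \leq 4bk \).
The product of the numbers \( p^k \) over the other primes is at most \( |Q|^{1/4b} \), so their product over the good primes is at least \( |Q|^{1/4b} \).

Let \( p \) be good. By Thompson's theorem~\cite[Theorem~5.3.11]{gorenstein}, \( P \) has a characteristic subgroup \( K \) such that \( C_P(K) = Z(K) \) and \( K/Z(K) \) is elementary abelian.
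Put \( Z = Z(K) \) and \( \exp Z = p^e \), so \( e \geq 1 \).
If \( \alpha \) is a \( p \)-automorphism of \( Z \) and \( p^j \geq n \), then \( \alpha^{p^j} \) is trivial on \( Z/Z^p \), and hence \( \alpha^{p^{j+e-1}} = 1 \).
Also \( C_P(Z)/Z \) embeds in \( \Hom(K/Z, Z) \), since the same theorem gives \( [P, K] \leq Z \). So \( C_P(Z)/Z \) has exponent dividing \( p \). Altogether,
\[ k \leq 2e + \lceil \log_p n \rceil \leq 2e + 1 + \log_2(4bk). \]
As \( e \geq 1 \), this implies \( e \geq ck \). The characteristic subgroup \( A_p = Z^{p^{\lfloor e/2 \rfloor}} \) has exponent at least \( p^{e/2} \) and rank at most \( 2n/e \), which is bounded.
Let \( A \) be the product of the \( A_p \) over the good primes.
\end{proof}

\begin{lemma}\label{fixed}
Let \( B \leq K \) be normal subgroups of \( Q \), where \( B \) is abelian and \( [B_p, K] \leq B_p^{2p} \) for each Sylow \( p \)-subgroup \( B_p \) of \( B \).
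Let \( V \) be a faithful irreducible \( \CC Q \)-module. If \( y \) is uniform in \( K \), then \( \E \dim C_V(y) \leq \dim V / \exp B \).
\end{lemma}
\begin{proof}
Fix \( y \in K \). We first show that for every \( m \geq 1 \) the endomorphism \( S_m = 1 + y + \dots + y^{m-1} \) of \( B \) has image \( B^m \).
Write \( B_p \) additively and put \( \delta = y - 1 \), so that \( \delta B_p \leq 2pB_p \). Then
\[ S_m - m = \sum_{l=2}^m \frac{m}{l}\binom{m-1}{l-1}\delta^{l-1}. \]
For \( l \geq 2 \) the number \( (2p)^{l-1}/l \) has positive \( p \)-adic valuation. Hence \( (S_m - m)B_p \leq pmB_p \), which gives \( S_mB_p = mB_p \).

It suffices to bound the mean of \( \dim C_V(ya) \) over \( a \in B \). Decompose \( V = \bigoplus_\lambda V_\lambda \) into eigenspaces for \( B \).
The characters \( \lambda \) are conjugate and \( V \) is faithful, so each of them has order \( \exp B \). All the elements \( ya \) permute the eigenspaces in the same way.
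Consider the sum of the eigenspaces in the orbit of \( V_\lambda \), and let \( m \) be the length of this orbit.
The fixed space of \( ya \) on this sum is isomorphic to the fixed space of \( (ya)^m = y^m S_m(a) \) on \( V_\lambda \).
The element \( S_m(a) \) acts on \( V_\lambda \) as a scalar which is uniformly distributed in \( \lambda(B^m) \), and \( |\lambda(B^m)| \geq (\exp B)/m \).
So the mean dimension of the fixed space is at most \( m \dim V_\lambda / \exp B \). Now sum over the orbits.
\end{proof}

Put \( s = 2R \), where \( R \) comes from Lemma~\ref{abelian}. Call a normal series \( Q = Q_0 \geq Q_1 \geq \dots \geq Q_{h+1} = 1 \) \emph{admissible}
if \( Q_i/Q_{i+1} \) is abelian or semisimple for \( i < h \), and \( Q_h \) is either abelian or the \( s \)-th derived subgroup of a nilpotent normal subgroup of \( Q \).
The image of an admissible series in a quotient is admissible. Let \( \gamma_i \) be the uniform measure on \( \langle y \rangle \), where \( y \) is a uniformly random element of~\( Q_i \).

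\begin{proposition}\label{cyclic}
Suppose that \( Q \) has an admissible series as above and that \( \exp F(Q) \geq |Q|^{1/2b} \).
Then for every faithful irreducible character \( \chi \) of \( Q \) there is \( i \leq h \) with \( r_{\gamma_i}(\chi) \leq |Q|^{-c/(h+1)} \).
\end{proposition}
\begin{proof}
We may assume that \( Q \neq 1 \). Take \( A \) from Lemma~\ref{abelian}, and put \( A_i = A \cap Q_i \) and \( n_i = \exp A_i \).
For some \( i \leq h \) we have \( n_i/n_{i+1} \geq |Q|^{c/(h+1)} \). The normal subgroup \( B = A_i^{n_{i+1}} \) has exponent \( n_i/n_{i+1} \),
so it suffices to check that Lemma~\ref{fixed} applies with \( K = Q_i \).

Since \( A_i \neq A_{i+1} \), the factor \( Q_i/Q_{i+1} \) is not semisimple. If it is abelian, then \( [A_i, Q_i] \leq A_{i+1} \) and so \( [B, Q_i] = 1 \).
Otherwise \( Q_i = F^{(s)} \) for a nilpotent normal subgroup \( F \), which contains \( B \).
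Then \( F \) induces a \( p \)-group of automorphisms on \( B_p/B_p^{2p} \), an abelian group of order at most \( p^{2R} \).
This group of automorphisms stabilizes a series of length at most \( 2R \), so its derived length is at most \( 2R = s \). Hence \( [B_p, Q_i] \leq B_p^{2p} \).
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{pig}}\label{mainsec}

\noindent\emph{Proof of Theorem~\ref{pig}.}
Let \( G \in \PP_b \). Continue the series of Proposition~\ref{series}(2) by the first \( s \) steps of the derived series of \( \Phi(G) \). This gives an admissible series
\[ G = G_0 \geq G_1 \geq \dots \geq G_h = \Phi(G)^{(s)} \geq G_{h+1} = 1 \]
with \( h \) bounded. It is enough to prove the following: if \( G/G_i \) is a product of \( k \) cyclic subgroups,
then \( \overline{G} = G/G_{i+1} \) is a product of \( k' \) cyclic subgroups, where \( k' \) depends only on \( k \) and~\( b \).

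Put \( N = G_i/G_{i+1} \). There is a product \( X \) of \( k \) cyclic subgroups of \( \overline{G} \) with \( XN = \overline{G} \).
If \( N \) is semisimple, then we are done by Proposition~\ref{semisimple}.

Otherwise \( N \) is nilpotent, and the images of \( G_0, \dots, G_{i+1} \) form an admissible series of \( \overline{G} \).
Let \( \gamma_0, \dots, \gamma_i \) be the associated random measures, and let \( \mu \) be the uniform measure on a transversal of \( N \) contained in \( X \).
Let \( \chi \) be an irreducible character of \( \overline{G} \) and put \( Q = \overline{G}/\ker\chi \).
The image of \( \mu \) in \( Q \) is uniform modulo the image of \( N \), and the images of the \( \gamma_j \) are the measures associated with the image of our series. Since
\[ \exp (Q/F(Q)) \cdot \exp F(Q) \geq \exp Q \geq |Q|^{1/b}, \]
one of the two factors on the left is at least \( |Q|^{1/2b} \). If it is the first, then \( r_\mu(\chi) \leq 2|Q|^{-c} \) by Proposition~\ref{transversal}.
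If it is the second, then \( r_{\gamma_j}(\chi) \leq |Q|^{-c} \) for some \( j \) by Proposition~\ref{cyclic}. Lemma~\ref{criterion} completes the proof. \qed
\medskip

\noindent\emph{Proof of Theorem~\ref{main}.}
Clearly \( |Q| \leq (\exp Q)^{1/\epsilon} \) for all quotients \( Q \). By Theorem~\ref{pig}, it remains to bound the degrees of the alternating sections of \( G \) in terms of~\( \epsilon \).

Let \( T^n \) be a nonabelian chief factor, and let \( Q \leq \Aut T \wr \Sym(n) \) be the group which \( G \) induces on it.
Landau's theorem gives \( \meo \Sym(n) = e^{o(n)} \), so \( |T|^{\epsilon n} \leq \meo Q \leq |T|^2 e^{o(n)} \). Hence \( n \) is bounded in terms of \( \epsilon \). Next,
\[ |T|^{\epsilon n} \leq \meo Q \leq n!\, (|\Out T| \cdot \meo T)^n, \]
so \( \meo T \geq |T|^{\epsilon/2} \) if \( |T| \) is large in terms of \( \epsilon \). This excludes alternating groups of large degree.
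It also excludes classical groups of large dimension, because \( \meo \GL_l(q) < q^l \).
So every nonabelian composition factor of \( G \) is a linear group of degree bounded in terms of \( \epsilon \).
By~\cite[Theorem~5.7A]{dixonMortimer}, the degree of an alternating section of a finite linear group is bounded in terms of the dimension.
A simple section of \( G \) is a section of one of its composition factors, so we are done. \qed
\medskip

\noindent\emph{Proof of Corollary~\ref{prof}.}
Counting shows that (1) implies (2), and the proof of Theorem~\ref{main} shows that (2) implies (3).
Assume (3). Every finite group embeds in all large alternating groups, so for some \( b \) all finite continuous quotients of \( G \) lie in \( \PP_b \).
Take \( k \) from Theorem~\ref{pig}. For an open normal subgroup \( N \), the tuples \( (g_1, \dots, g_k) \) with \( G = \langle g_1 \rangle \cdots \langle g_k \rangle N \)
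form a nonempty closed set, which decreases with \( N \). By compactness one tuple works for all \( N \).
The product of the closures of the groups \( \langle g_i \rangle \) is then closed and dense, so it equals~\( G \). \qed

\section{Proof of Theorem~\ref{embed}}\label{embedsec}

We use triangular matrices indexed by a partially ordered set. Its elements will be integers, but the partial order \( \prec \) will be unrelated to their size.
For \( x \prec y \), let \( \omega(x, y) \) be the largest integer in the interval \( \{ z \mid x \preceq z \preceq y \} \).

\begin{lemma}\label{poset}
For every \( n \geq 1 \) there is a finite partially ordered set of integers which contains a chain with \( n+1 \) elements, and on which \( \omega \) takes each value at most \( 8 \) times.
\end{lemma}
\begin{proof}
We build an acyclic directed graph, and write \( x \prec y \) if there is a path of positive length from \( x \) to \( y \).
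Start with the path \( 0 \to 1 \to \dots \to n \), and put \( l(i) = i-1 \) for \( 1 \leq i \leq n \). The functions \( l \) and \( r \) below are partially defined.
Call a pair \( x \prec y \) \emph{bad} if either
\[ \omega(x, y) = y \text{ and } x \notin \{ l(y), l(l(y)) \}, \quad \text{or} \quad \omega(x, y) = x \text{ and } y \notin \{ r(x), r(r(x)) \}. \]
As long as there is a bad pair \( x \prec y \), add the next unused integer \( z \) as a vertex, add the arrows \( x \to z \to y \), and put \( l(z) = x \), \( r(z) = y \).
This does not change the order on the old vertices, and the pair \( x \prec y \) is never bad again.
At every stage each vertex lies on a path from \( 0 \) to \( n \), and each arrow has the form \( l(w) \to w \) or \( w \to r(w) \), where \( w \) is its larger end.

We claim that the process stops. The \emph{type} of a path is the word in the letters \( \mathsf{a}, \mathsf{d} \) recording whether each arrow leads to a larger or a smaller integer.
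Order types first by length and then lexicographically, with \( \mathsf{a} < \mathsf{d} \).
The description of the arrows shows that a path joining a bad pair has length at least \( 3 \) or has type \( \mathsf{da} \).
The new path \( x \to z \to y \) has the smaller type \( \mathsf{ad} \).
So every path from \( 0 \) to \( n \) through \( z \) has smaller type than some old path from \( 0 \) to \( n \) containing all its other vertices.

Define the \emph{weight} of a vertex as the largest type of a path from \( 0 \) to \( n \) through it.
We have shown that adding \( z \) does not change the old weights, and that \( z \) has smaller weight than both \( l(z) \) and \( r(z) \).
All weights have length at most \( n \), and a new vertex \( z \) is determined by the pair \( (l(z), r(z)) \).
By downward induction on the weight, only finitely many vertices of each weight are created. This proves the claim.

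At the end, suppose that \( \omega(x, y) = w \). As there are no bad pairs, \( x \in \{ w, l(w), l(l(w)) \} \) and \( y \in \{ w, r(w), r(r(w)) \} \).
Since \( x \neq y \), there are at most \( 8 \) possibilities.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{embed}.}
For \( w \geq 2 \), let \( K_w \) be the subfield of order \( p^{2^w} \) in the algebraic closure of \( \F_p \). These fields form an increasing chain.
Let \( m_w \) be the odd part of \( p^{2^{w-1}} + 1 \), and let \( T_w \leq K_w^\times \) be the subgroup of order \( m_w \).
The numbers \( m_w \) are pairwise coprime. Since \( 4 \nmid p^{2^{w-1}} + 1 \), we have \( m_w \geq 5 \) and \( |K_w| < (2m_w)^2 < m_w^3 \).

Let \( \Pi \) be a finite partially ordered set of integers \( w \geq 2 \) on which \( \omega \) takes each value at most \( 8 \) times.
Consider matrices with rows and columns indexed by \( \Pi \), and let \( e_{xy} \) be the matrix units. The matrices
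\[ 1 + \sum_{x \prec y} a_{xy} e_{xy}, \qquad a_{xy} \in K_{\omega(x, y)}, \]
form a \( p \)-group \( P \), because \( \omega \) does not decrease when an interval is enlarged.
The group \( P \) is the product, in a suitable order, of the subgroups \( X_{xy} = 1 + K_{\omega(x,y)} e_{xy} \).
It is normalized by the cyclic group of diagonal matrices \( T = \prod_{w \in \Pi} T_w \). Put \( G(\Pi) = P \rtimes T \).

We show that the soluble group \( G = G(\Pi) \) lies in \( \PP_{25} \). Let \( m \geq 1 \), and suppose that \( m_w \nmid m \).
Then \( G^m \) contains a nontrivial element of \( T_w \). Taking commutators with it, we see that \( G^m \) contains all subgroups \( X_{xw} \) and \( X_{wy} \).
If \( x \prec w \prec y \) and \( \omega(x, y) = w \), then \( X_{xy} = [X_{xw}, X_{wy}] \). So \( X_{xy} \leq G^m \) whenever \( \omega(x, y) = w \). Therefore
\[ |G : G^m| \leq |T : T^m| \prod_{m_w \mid m} |K_w|^8 \leq m \prod_{m_w \mid m} m_w^{24} \leq m^{25}. \]
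By Theorem~\ref{pig}, \( G(\Pi) \) is a product of \( k \) cyclic subgroups for an absolute constant~\( k \).

Let \( \Pi_1, \Pi_2, \dots \) be the sets given by Lemma~\ref{poset}, translated so that they are disjoint and consist of integers \( w \geq 2 \).
The group \( G(\Pi_n) \) contains the full unitriangular group of degree \( n+1 \) over \( \F_p \), hence every \( p \)-group of order at most \( n+1 \). This proves the first statement.

The product \( G(\Pi_1) \times \dots \times G(\Pi_n) \) is the group of the disjoint union \( \Pi_1 \sqcup \dots \sqcup \Pi_n \), so it is also a product of \( k \) cyclic subgroups.
By compactness, \( \prod_{n \geq 1} G(\Pi_n) \) is a product of \( k \) procyclic subgroups.
It contains every countable product of finite \( p \)-groups, and hence every countably based pro-\( p \) group. \qed

\section{Proof of Theorem~\ref{randhp}}\label{hpsec}

In this section \( C \) and \( c \) depend only on \( n \), the prime \( p \geq n \) is large, and \( G \) is as in Theorem~\ref{randhp}.
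Every nontrivial \( p \)-element of \( G \) has order \( p \). Let \( \nu \) be the uniform measure on the set of \( p \)-elements of \( G \), including the identity.
For an irreducible character \( \chi \), consider the real number \( \lambda_\chi = \sum_x \nu(x)\chi(x)/\chi(1) \).

\begin{lemma}\label{unipotent}
We have \( \sum_\chi \chi(1)^2\lambda_\chi^4 \leq C \), and \( |\lambda_\chi| \leq Cp^{-1/2} \) for \( \chi \neq 1 \).
\end{lemma}
\begin{proof}
By a consequence of the Larsen--Pink theorem, \( G/O_p(G) \) is a central product of at most \( C \) quasisimple groups of Lie type in characteristic \( p \) and of rank at most \( C \);
see~\cite[Corollary~3.1]{liebeckPyber} and~\cite[Section~5]{skresanov}. As \( p \) is large, their centers are \( p' \)-groups.
The measure \( \nu \) is invariant under multiplication by \( O_p(G) \), so \( \lambda_\chi = 0 \) unless \( O_p(G) \leq \ker\chi \).
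In the latter case \( \lambda_\chi \) is the product of the corresponding numbers for the quasisimple factors. So we may assume that \( G \) is quasisimple.

Let \( U \) be a Sylow \( p \)-subgroup, \( l \) the untwisted rank and \( q \geq p \) the field parameter.
Then \( |G| \leq Cq^l|U|^2 \), and \( \chi(1) \geq cq^l \) for \( \chi \neq 1 \) by~\cite{landazuriSeitz}.
By Steinberg's theorem~\cite[Theorem~6.6.1]{carter}, \( G \) has exactly \( |U|^2 \) elements of \( p \)-power order. The Plancherel formula gives
\[ \sum_\chi \chi(1)^2\lambda_\chi^2 = |G|/|U|^2 \leq Cq^l. \]
Hence \( \lambda_\chi^2 \leq Cq^{-l} \) for \( \chi \neq 1 \), and both claims follow.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{randhp}.}
Let \( x_1, x_2, \dots \) be independent with distribution \( \nu \). Conditionally on \( x_i \neq 1 \), the group \( \langle x_i \rangle \) is a uniformly random subgroup of order \( p \).
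Replacing trivial factors by independent random subgroups of order \( p \) only enlarges a product, so we may work with the groups \( \langle x_i \rangle \).
Let \( \eta_j \) be the proportion of elements of \( G \) outside \( \langle x_1 \rangle \cdots \langle x_j \rangle \).

We first cover most of \( G \). Let \( \mu_i \) be uniform on \( \langle x_i \rangle \). For \( 0 < t < p \) the element \( x_i^t \) has distribution \( \nu \), so \( r_{\mu_i}(\chi) \leq 1/p + |\lambda_\chi| \).
Put \( m = \lceil d + 3\log_2 d \rceil + 5 \), so that \( 6 \leq m \leq 10d \), and let \( \mu = \mu_1 * \dots * \mu_m \). Then
\[ \eta_m \leq \frac{1}{|G|}\sum_g (|G|\mu(g) - 1)^2 = |G|\sum_g \mu(g)^2 - 1. \]
Separating the first four terms of the binomial expansion, we have
\[ (1/p + |\lambda_\chi|)^m \leq 4m^3p^{3-m} + m^4\lambda_\chi^4\,(1/p + |\lambda_\chi|)^{m-4}. \]
So Lemmas~\ref{moment} and~\ref{unipotent} give
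\[ \E\, \eta_m \leq 4m^3p^{d+3-m} + Cm^4(Cp^{-1/2})^{m-4} \leq C/p. \]
Thus \( \eta_m \leq p^{-1/2} \) with probability at least \( 1 - Cp^{-1/2} \).

Next we show that the uncovered set shrinks doubly exponentially, in the spirit of the argument of Babai and Erd\H{o}s~\cite{babaiErdos}.
Fix \( x_1, \dots, x_j \), let \( Y \) be the uncovered set, and put \( \eta = \eta_j \). If \( g \) is still uncovered after the next step, then \( g \in Y \) and \( gx_{j+1} \in Y \).
Put \( w_\chi = \chi(1)|G|^{-2}\tr \pi(1_Y)^*\pi(1_Y) \). Then \( \sum_\chi w_\chi = \eta \) and \( 0 \leq w_\chi \leq \chi(1)^2\eta^2 \).
By the Plancherel formula, H\"older's inequality and Lemma~\ref{unipotent},
\[ \E\, \eta_{j+1} \leq \sum_\chi \lambda_\chi w_\chi \leq \Bigl( \sum_\chi \lambda_\chi^4 w_\chi \Bigr)^{1/4} \eta^{3/4} \leq C\eta^{5/4}. \]
So \( \eta_{j+1} \leq \eta_j^{9/8} \), except with conditional probability at most \( C\eta_j^{1/8} \).
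It follows that \( \eta_{m+i} \leq p^{-(9/8)^i/2} \) for all \( i \geq 0 \), except with probability at most
\[ Cp^{-1/2} + C\sum_{i \geq 0} p^{-(9/8)^i/16}. \]
This is less than \( \epsilon \) for large \( p \). Since \( (9/8)^6 > 2 \), for \( i = \lceil 6\log_2(2d) \rceil \) we get \( \eta_{m+i} < p^{-d} = 1/|G| \), that is, \( \eta_{m+i} = 0 \).
It remains to note that \( m + i \leq d + 9\log_2 d + 13 \). \qed

\end{document}
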